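\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cT}{\mathcal T}
\newcommand{\e}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}

\title[Flows without a Lagrangian continuation]{Lagrangian mean curvature flows without a Lagrangian continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E10, 53D12, 53C38}

\begin{abstract}
The mean curvature flow preserves the Lagrangian condition while it is smooth. We prove that this can fail beyond a singularity for every weak solution, that is, for every unit regular Brakke flow which is cyclic mod 2. In a K\"ahler--Einstein manifold of complex dimension $n\ge2$, every closed Lagrangian submanifold is Hamiltonian isotopic to one whose smooth flow has no extension to a Lagrangian weak solution defined for all time. For $n\ge3$ there are embedded Lagrangian submanifolds from which no such solution starts at all. Both phenomena are stable under perturbation, and both occur for almost calibrated Lagrangians in Calabi--Yau manifolds.
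\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a closed Lagrangian submanifold of a Calabi--Yau manifold of complex dimension $n$. Smoczyk \cite{Sm} proved that its mean curvature flow consists of Lagrangian submanifolds for as long as it is smooth. The same holds in K\"ahler--Einstein manifolds \cite{Sm2}. On this theorem rests the programme of Thomas and Yau \cite{TY} to construct special Lagrangian submanifolds by the flow. But the flow need not stay smooth. Neves \cite{Ne} found singularities in every Hamiltonian isotopy class of surfaces, and Sz\'ekelyhidi \cite{Sz} found stable ones with arbitrarily small oscillation of the Lagrangian angle. Mean curvature flow itself can be continued weakly \cite{Br,Il}. So the basic question is whether some weak continuation stays Lagrangian.

The known results are positive. Lotay, Schulze and Sz\'ekelyhidi \cite{LSS2} continue the flow of surfaces through neck pinches, and Lotay and Oliveira \cite{LO} continue almost calibrated flows with circle symmetry for all time. Joyce \cite[\S1, (v)]{Jo} predicted, however, that continuation can be impossible when the Floer cohomology is obstructed. He also predicted that a flow with unobstructed initial data can need a surgery while it is still smooth (see also \cite[\S1]{JLT}). We know of no proof of either prediction in the literature. The existence of the singularities that are expected to be responsible is listed as open in \cite{Sz}.

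We answer the question negatively in every dimension $n\ge2$, for the standard class of weak solutions (Definition 1.1). No grading, exactness or bound on the topology is assumed for these solutions. There are two results.

First, every closed embedded Lagrangian $\Sigma$ has a local Hamiltonian perturbation whose flow becomes singular at a time $T<\infty$ and has the following property. No Lagrangian weak solution that agrees with the smooth one on $[0,\delta T]$ exists up to the time $(1+\delta)T$. Here $\delta>0$ is prescribed (Theorem 4.2). Such examples occur among the Lagrangian spheres in K3 surfaces that are stable in the sense of Thomas and Yau. So their conjecture fails even if the flow may be continued weakly from its singular time on.

Second, for $n\ge3$ a local modification of $\Sigma$ gives an embedded Lagrangian from which no Lagrangian weak solution whatever exists up to the time $\delta$ (Theorem 4.5). In both results the initial data form an open set, and they are almost calibrated if $\Sigma$ is special Lagrangian.

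The proof uses no Floer theory. Our model surfaces in $\C^2$ contain a long, slowly varying family of plane curves with a parameter $X$. For $X>0$ the curve is a pair of crossing lines, and for $X<0$ the crossing has been opened. A weak flow of curves may keep a crossing for any length of time and then open it. We show that the Lagrangian condition gives a conservation law along the family, which forces the opening time to be an explicit function $\tau(X)$ of the initial data. If $\tau(X)<0$ for some $X>0$, no Lagrangian weak solution survives. If $\tau(X)$ is positive but small, a surviving solution has to leave the classical one long before the first singularity.

Paragraph 1 collects facts on weak solutions. In paragraph 2 we build the models from a translating soliton of Joyce, Lee and Tsui \cite{JLT}. Paragraph 3 contains the conservation law and a lower bound for the smooth existence time. In paragraph 4 we insert the models into a given Lagrangian, a device taken from Neves \cite{Ne}, and prove the theorems. Some remarks and questions conclude the paper.

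\section{Notations and preliminary results}

On $\C^n$ we use coordinates $z_j=x_j+iy_j$, the forms $\omega=\sum dx_j\wedge dy_j$ and $\Omega=dz_1\wedge\dots\wedge dz_n$, and the vector $e_1=\partial/\partial x_1$. The angle $\theta$ of an oriented Lagrangian is defined by $\Omega|_L=e^{i\theta}d\mu$. The mean curvature vector is $H=J\nabla\theta$, and $A$ is the second fundamental form. We call $L$ \emph{graded} if $\theta$ is a real valued function, and \emph{almost calibrated} if its oscillation is less than $\pi$. Along a smooth flow in $\C^n$ the angle and the coordinate functions satisfy the heat equation. If the flow is a graph $y=y(x,t)$, then $\theta=\operatorname{tr}\arctan Dy$ and
\begin{equation}\label{graph}
\partial_iy_j=\partial_jy_i,\qquad \partial_ty_j=\partial_j\theta .
\end{equation}

\begin{definition}
A family of Radon measures $\mu_t$, $0\le t<T$, is a \emph{weak flow} if it is an $n$-dimensional integral Brakke flow \cite{Il} which is

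(a) \emph{unit regular} \cite{SW}: it is smooth in a space-time neighbourhood of each point with $t>0$ and Gaussian density one;

(b) \emph{cyclic mod 2} \cite{Wh2}: for almost every $t$ the associated flat chain mod 2 has no boundary.

It \emph{starts from} an immersed submanifold $L$ if $\mu_0$ is the area measure of $L$ and $\mu_t\to\mu_0$ as $t\to0$. It is \emph{Lagrangian} if for almost every $t$ the approximate tangent planes are Lagrangian $\mu_t$-almost everywhere.
\end{definition}

\begin{remark}
Condition (a) excludes the sudden disappearance of a sheet, and (b) excludes triple junctions. Smooth immersed flows are weak flows. By elliptic regularization, a weak flow defined for all time starts from every closed embedded submanifold of a compact manifold \cite{Il,Wh2,SW}. We identify flows that differ only at countably many positive times.
\end{remark}

We use the following known facts in Euclidean space. Parts (b) and (c) also apply to flows in a fixed manifold which is dilated by factors tending to infinity. Indeed, an isometric embedding turns these into flows with a forcing term that tends to zero \cite[\S4]{Wh1}.

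\begin{proposition}
{\rm(a)} \cite{Br,Hu,Il} The support of $\mu_t$ lies within distance $\sqrt{2nt}$ of that of $\mu_0$. Huisken's monotonicity formula holds, with equality only for self-similar flows. The Gaussian density is at least one on the space-time support for $t>0$.

{\rm(b)} \cite{Il,SW,Wh2} A sequence of weak flows with locally uniformly bounded initial mass has a subsequence that converges to a weak flow. For almost every $t$ a further subsequence converges as varifolds. For $t>0$ the space-time supports converge, and the convergence is smooth near points of density one of the limit.

{\rm(c)} {\rm(Pseudolocality)} For each $\kappa>0$ there is an $r>0$ with the following property. Let a weak flow in $B_r(p)$ start from a single graph through $p$ with slope at most $1/r$ over a plane through $p$. Then for $t\le1$ the flow in $B_{1/\kappa}(p)$ is a single graph over this plane with height and slope at most $\kappa$. The graph is continuous up to $t=0$, and smooth with $|A|^2\le1/t$ for $t>0$.
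\end{proposition}

For (c) see \cite[Theorem 1.5]{INS}. It holds for weak flows because the local monotonicity formula makes all density ratios close to one, so that White's regularity theorem \cite{Wh1,SW} applies. We use (c) at all parabolic scales. By the varifold convergence in (b), limits of Lagrangian weak flows are Lagrangian.

We say that $L_k$ \emph{converges regularly} to $L$ if the area measures converge and if, outside a closed set of measure zero in $L$, the convergence is locally $C^1$ with multiplicity one.

\begin{lemma}
If $L_k$ converges regularly to $L$, then every limit of weak flows starting from $L_k$ starts from $L$.
\end{lemma}

\begin{proof}
By Brakke's inequality $\mu_{0+}=\lim_{t\to0}\mu_t$ exists and $\mu_{0+}\le\mu_0$. At a point of $C^1$ convergence, 1.2(c) applies at each sufficiently small scale to all large $k$. Hence $\mu_{0+}$ has density one there. These points have full measure.
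\end{proof}

The next observation is familiar from the study of translators; compare \cite{LSS1}.

\begin{lemma}
A Lagrangian weak flow in $\C\times\C^{n-1}$ that starts from $\R\times L$ is the product of $\R$ with a Lagrangian weak flow that starts from $L$.
\end{lemma}

\begin{proof}
Comparison with large spheres keeps the support in $\{y_1=0\}$. A Lagrangian plane in this hyperplane contains $e_1$. For almost every $t$ the vector $H$ is normal almost everywhere \cite{Br}, so for each test function $\varphi$
$$\int\partial_{x_1}\varphi\,d\mu_t=\int\operatorname{div}_{\mu_t}(\varphi e_1)\,d\mu_t=-\int\varphi\langle H,e_1\rangle\,d\mu_t=0 .$$
Thus $\mu_t$ is invariant under translation by $\R e_1$ for almost every $t$. A Brakke flow has left limits and is continuous off a countable set of times, so we may assume this for every $t$. The defining properties pass to the factor.
\end{proof}

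For $0<\alpha<\pi/2$ let $C_\alpha=e^{i\alpha}\R\cup e^{-i\alpha}\R\subset\C$. Let $g^\alpha_t$ be the self-similar solution of the curve shortening equation
\begin{equation}\label{csf}
\partial_tg=(\arctan g')',\qquad g_0(x)=|x|\tan\alpha
\end{equation}
(see \cite{EH}). It is smooth and positive for $t>0$. We put $g^\alpha_t=g^\alpha_0$ for $t<0$ and define
$$E_{\alpha,s}(t)=\operatorname{graph}(g^\alpha_{t-s})\cup\operatorname{graph}(-g^\alpha_{t-s}).$$
This flow equals $C_\alpha$ up to the time $s$, and then opens into an upper and a lower curve. Let $E'_{\alpha,s}$ be the analogous flow that opens into a left and a right curve.

\begin{lemma}
{\rm(a)} A weak flow on $[0,T)$ that starts from $C_\alpha$ is $E_{\alpha,s}$ or $E'_{\alpha,s}$ for some $s\in[0,T]$.

{\rm(b)} If $s<0$, a weak flow that starts from $E_{\alpha,s}(0)$ is $E_{\alpha,s}$.
\end{lemma}

\begin{proof}
(a): A Gaussian integral of $C_\alpha$ equals two if it is centred at the origin, and is smaller otherwise. So the density is less than two except possibly at points $(0,t)$. If it equals two there, the flow is self-similar on $(0,t)$ and hence equal to $C_\alpha$. Let $s$ be the supremum of these $t$, with $s=0$ if there are none, and assume $s<T$. By 1.2(a) and (c) there is an $R$ such that for $t>s$ the flow outside $B_{R\sqrt{t-s}}(0)$ consists of four graphs over the four rays.

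Consider a tangent flow at a time $t>s$. Its slices are geodesic networks for the Gaussian metric \cite{AA}. Their density is less than two, and an even number of edges meet at each vertex. So they are smooth and embedded with multiplicity one, and hence lines or circles \cite{AL}. Thus for $t>s$ the flow is smooth and embedded, apart from isolated points at which a closed component disappears. A closed component could be followed backwards in time to $s$, and the area it encloses would increase. This is impossible, since it lies in $B_{R\sqrt{t-s}}(0)$.

For $t>s$ the flow therefore consists of two disjoint smooth arcs. Each joins two adjacent rays, and converges uniformly to their union as $t\to s$. This union is a Lipschitz graph. Comparison with small vertical translates of its self-similar evolution shows that the arc equals that evolution.

(b): Put $E_{\alpha,s}(t)$, $s\le t\le0$, in front of the flow. By 1.2(c) the result is smooth near $t=0$, so (a) applies.
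\end{proof}

\section{The model surfaces}

For small $c>0$ let $\gamma(\sigma)$ be the plane curve with
$$\gamma'=e^{i\vartheta},\qquad\vartheta'=\langle\gamma,i\gamma'\rangle,\qquad\gamma(0)=ic,\qquad\vartheta(0)=0 .$$
Then $\gamma(-\sigma)=-\overline{\gamma(\sigma)}$, and differentiation gives
$$\bar\gamma\gamma'=(\tfrac12|\gamma|^2-i\vartheta)',\qquad(\tfrac12|\gamma|^2)''=1+\vartheta'^2,\qquad\vartheta'=ce^{(c^2-|\gamma|^2)/2}\le ce^{-\sigma^2/2}.$$
So $\vartheta$ increases from $-\alpha_0$ to $\alpha_0$, where $\alpha_0>0$ tends to zero with $c$. We put $a_0=\tan\alpha_0$. The curve stays at bounded distance from the graph of $a_0|x|$, and $\sqrt{2t}\,\gamma$ is the graph of $g^{\alpha_0}_t$. The translator $\cT$ of \cite[Theorem G]{JLT} is the image of
$$F(\sigma,q)=\bigl(\tfrac12(|\gamma|^2-c^2-q^2)-i\vartheta,\ q\gamma\bigr),\qquad(\sigma,q)\in\R^2 .$$

Let $G$ be the group of order four generated by complex conjugation and $(z_1,z_2)\mapsto(z_1,-z_2)$. Let $\HH=\{x\in\R^2:x_2\ge0\}$. We call $u\in C^1(\HH)\cap C^\infty(\HH\setminus\{0\})$ \emph{admissible} if its even reflection is smooth across the positive $x_1$-axis and its odd reflection is smooth across the negative one. Then the $G$-orbit $L(u)$ of the graph of $\nabla u$ is an immersed Lagrangian over $x\ne0$. It is a connected double cover with sheets $\pm y$, and its self-intersections lie over the critical points of $u$. We orient it by $dx_1\wedge dx_2$. The \emph{sign conditions} are
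$$\partial_2u>0\ \text{ on }\HH\setminus([0,\infty)\times\{0\}),\qquad\partial_1u<0\ \text{ on }(0,\infty)\times\{0\}.$$
They hold for the admissible harmonic function $W=-\re(x_1+ix_2)^{3/2}$.

\begin{proposition}
{\rm(a)} $\cT$ is a properly embedded Lagrangian plane with $\theta=\vartheta=-y_1$. Its area ratios and all $\nabla^jA$ are bounded.

{\rm(b)} $\cT=L(u)$ for an admissible $u$ which satisfies the sign conditions.

{\rm(c)} We have $|\nabla u-(0,a_0x_2)|\le C(1+|x|)^{1/2}$, and $D^2u-\operatorname{diag}(0,\tan\vartheta)\to0$ as $|x|\to\infty$. Moreover $u(x_1,0)/x_1\to-\alpha_0$ as $x_1\to+\infty$.
\end{proposition}

\begin{proof}
The vectors $F_\sigma=\gamma'(\bar\gamma,q)$ and $F_q=(-q,\gamma)$ are Hermitian orthogonal, both have squared length $|\gamma|^2+q^2$, and $\Omega(F_\sigma,F_q)=(|\gamma|^2+q^2)\gamma'$. So $F$ is a Lagrangian immersion with $\theta=\vartheta=-y_1$, and $H=-J\nabla y_1=e_1^\perp$. The second derivatives of $F$ are $O(1+|q|)$, so $A$ is bounded. Since $\cT+te_1$ is a mean curvature flow, all $\nabla^jA$ are bounded.

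Changes of the signs of $\sigma$ and $q$ induce the action of $G$. The map $(\sigma,q)\mapsto x$ is proper, and its Jacobian $(\frac12|\gamma|^2)'\re\gamma+q^2\cos\vartheta$ is positive away from the origin. It therefore maps the quadrant $\sigma,q\ge0$ bijectively onto $\HH$. The side $q=0$ goes to the positive axis and the side $\sigma=0$ to the negative axis. The image of the quadrant under $F$ is thus the graph of $\nabla u=(-\vartheta,q\im\gamma)$, where $u(0)=0$. This gives (b), embeddedness, and the last assertion of (c).

On the quadrant $\im\gamma-a_0\re\gamma$ is bounded. From $q^2\le(c+\sigma)^2+2|x_1|$ and $q\sigma\cos\alpha_0\le x_2$ we get $q^2\le C(1+|x|)$, and the first assertion of (c) follows. Next, $|\nabla y_1|^2=\vartheta'^2/(|\gamma|^2+q^2)$ tends to zero at infinity. A Lagrangian plane of angle $\vartheta$ on which $dy_1=0$ is $\R\times e^{i\vartheta}\R$. This proves the second assertion. In particular, outside a compact set $\cT$ has two sheets of bounded slope, which bounds the area ratios.
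\end{proof}

Now fix smooth functions $w\ge1$ and $h\ge0$ of $x_1$ such that $w-1$ and $h$ have compact support in $(1,3)$. We define
\begin{equation}\label{tau}
\alpha(X)=\arctan(a_0w(X)),\qquad\tau(X)=\frac{\alpha_0\,(X-h(X))}{\alpha(X)} .
\end{equation}
Thus $\tau(X)=X$ for $X\le1$. We always choose $\alpha_0$ small depending on $w$, in particular so that $a_0w\le1$. Then we choose $\e>0$ small depending on all other data.

Let $\chi=\chi_1(x_1)\chi_2(x_2)$ be a product of cutoff functions. Here $\chi_1=1$ on $[-4,3]$, its support lies in $(-5,4)$, and $\chi_1'\le0$ for $x_1\ge0$. The function $\chi_2$ is nonincreasing, equals $1$ on $[0,8]$ and vanishes on $[9,\infty)$. Since $W>0$ on $[-5,4]\times[8,9]$, there is a constant $b$ with $bW>\frac12wx_2^2$ on that rectangle. Put $u^\e(x)=\e^4u(x/\e^2)$ and
\begin{equation}\label{U}
U=\chi\,\bigl(u^\e+\tfrac12a_0(w-1)x_2^2+\e^2\alpha_0h\bigr)+(1-\chi)\,a_0bW .
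\end{equation}
This function is admissible, and $L(U)$ coincides with $\e^2\cT$ over $[-4,1]\times[-8,8]$.

A Lagrangian in $\C^m$ is \emph{flat at infinity} if outside a compact set it coincides with a Lagrangian plane through the origin of angle zero.

\begin{proposition}
There are properly immersed Lagrangian planes $N_\e\subset\C^2$ with the following properties.

{\rm(a)} $N_\e$ is flat at infinity and $|\theta|\le\arctan\frac45$. Its self-intersections lie on $\R e_1$, and it is embedded if $h=0$.

{\rm(b)} In $B=\{|x|\le12,\ |y|\le1\}$ it coincides with $L(U)$, and $|\nabla U|\le\frac14$ for $|x|\le12$. Outside $\{|x|\le11,\ |y|\le\frac14\}$ it is embedded and independent of $\e$.

{\rm(c)} For each $r>0$ and all small $\e$ we have $|D^2U|\le Ca_0$ on $r\le|x|\le12$, where $C$ depends only on $w$.

{\rm(d)} The area ratios and all $\nabla^jA$ of $\e^{-2}N_\e$ are bounded independently of $\e$.
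\end{proposition}

\begin{proof}
By 2.1(c), $u^\e\to\frac12a_0x_2^2$ locally in $C^1$, and $|D^2u^\e|\le2a_0$ on $|x|\ge r$ for small $\e$. This gives (c) and the gradient bound in (b). It also gives $|\theta|\le Ca_0$ on all of $L(U)$, since $L(U)$ is the translator near $x=0$ and $U$ is harmonic for $|x|\ge11$.

The bracket in \eqref{U} satisfies the first sign condition, and also the second if $h=0$. For small $\e$ the bracket is smaller than $a_0bW$ where $\partial_2\chi<0$. It is larger than $a_0bW$ at the points of the positive axis where $\partial_1\chi<0$. So the derivatives of $\chi$ contribute with the right signs. Hence $U$ satisfies the first sign condition, and also the second if $h=0$.

Over $|x|\ge11$ the surface $L(U)$ is the parabola $(y_1-iy_2)^2=\frac94a_0^2b^2(x_1+ix_2)$. In polar coordinates $(r,\phi)$ on the $y$-plane this is the graph $x=\nabla Q(y)$, where $Q=k(r)\cos3\phi$ and $k$ is a positive multiple of $r^3$. On any such graph
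$$\Omega=(1-\det D^2Q-i\Delta Q)\,dy_2\wedge dy_1 .$$
We change $k$ for $r\ge2$. Let $p=rk'/k$ decrease from $3$ to $1.9$, with $|rp'|$ very small. One computes
\begin{align*}
\Delta Q&=(p^2-9+rp')\,kr^{-2}\cos3\phi,\\
-\det D^2Q&\ge(p^2-p+rp')(9-p)\,k^2r^{-4}\cos^23\phi .
\end{align*}
Since $1-\det D^2Q\ge2\sqrt{-\det D^2Q}$, we obtain, up to an arbitrarily small error,
$$|\tan\theta|\le\frac{9-p^2}{2\sqrt{p(p-1)(9-p)}}<0.78\qquad(1.9\le p\le3).$$
Once $p=1.9$ the Hessian decays, and we cut $k$ off at a radius so large that the Hessian stays small. The result is $N_\e$. This change is independent of $\e$ and creates no self-intersections, so (a) and (b) hold. Finally (d) follows from 2.1(a), 2.1(c) and \eqref{U}.
\end{proof}

The flow will be studied at the intermediate scale
$$P_\e=\e^{-1}N_\e,\qquad V_\e(x)=\e^{-2}U(\e x).$$

\begin{lemma}
Let $\e_k\to0$ and $X_k\to X\in[-1,2]$. Then $P_{\e_k}-\e_k^{-1}X_ke_1$ converges regularly to $\R\times E_{\alpha(X),X}(0)$. For $R>0$,
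\begin{equation}\label{pot}
V_{\e_k}(X_k/\e_k,R)\longrightarrow\int_0^Rg^{\alpha(X)}_{-X}\,dx_2-\begin{cases}0,&X\le0,\\ \alpha(X)\tau(X),&X\ge0.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Assume first that $w=1$ and $h=0$. On $\e\cT$ we have, with $p=\e q$,
$$y_1=-\e\vartheta,\qquad z_2=p\gamma(\sigma),\qquad2\e x_1=\e^2(|\gamma|^2-c^2)-p^2 .$$
Consider points at bounded distance from $\e_k^{-1}X_ke_1$. If $X<0$, then $p$ stays away from zero, so $\sigma$ is bounded. Solving the last equation for $p$ gives smooth convergence to $\R\times(\pm\sqrt{-2X}\gamma)$.

If $X\ge0$, then $p\to0$. Otherwise $\sigma$ would be bounded along a subsequence, and $X$ would be negative. So $z_2$ approaches $C_{\alpha_0}$. Where $z_2$ stays away from zero we have $\sigma\to\pm\infty$, and the tangent plane tends to $\R\times e^{\pm i\alpha_0}\R$. There are exactly two points $\pm y$ over each $x\ne0$. So off the axis $z_2=0$ the convergence is $C^1$ with multiplicity one. By the bound on the area ratios no mass concentrates on the axis.

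In general, the terms with $w$ and $h$ change $y$ by $\pm(0,a_0(w(X)-1)x_2)+o(1)$ in $C^1$, where the sign is that of $\sigma$. This turns $C_{\alpha_0}$ into $C_{\alpha(X)}$.

Finally $\partial_2V_{\e_k}(X_k/\e_k,\cdot)$ is nonnegative, and bounded on $[0,R]$ by 2.1(c). By the above it converges there to $g^{\alpha(X)}_{-X}$. The value $V_{\e_k}(X_k/\e_k,0)$ vanishes if $X_k\le0$, and by 2.1(c) it tends to $-\alpha_0(X-h(X))$ if $X\ge0$. This gives \eqref{pot}.
\end{proof}

\section{The flow of the model surfaces}

We now show that a Lagrangian weak flow has no freedom in choosing when to open the crossings.

\begin{proposition}
Let $t_2>\max_{[-1,2]}\tau$ and $\e_k\to0$. Suppose that $\mu^k$ is a Lagrangian weak flow on $[0,t_2)$ that starts from $P_{\e_k}$. Let $\mu^{k,X}$ be its translate by $-\e_k^{-1}Xe_1$. Then for every $X\in[0,2]$
$$\tau(X)\ge0\qquad\text{and}\qquad\mu^{k,X}\longrightarrow\R\times E_{\alpha(X),\tau(X)} .$$
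\end{proposition}

\begin{proof}
\emph{The possible limits.} Let $X_k\to X$ in $[-1,2]$. By 1.2(b), 1.3, 1.4 and 2.3, a subsequence of $\mu^{k,X_k}$ converges to $\R\times\nu$, where $\nu$ is a weak flow of curves starting from $E_{\alpha(X),X}(0)$. By Lemma 1.5, $\nu=E_{\alpha_0,X}$ if $X<0$. If $X\ge0$, then $\nu$ is $E_{\alpha(X),s}$ or $E'_{\alpha(X),s}$ with $0\le s\le t_2$.

Put $E^X=E_{\alpha_0,X}$ for $X\le0$ and $E^X=E_{\alpha(X),\max(\tau(X),0)}$ for $X\ge0$. We regard flows as measures on space-time and fix a metric that induces weak convergence. Let $d_k(X)$ be the distance between $\mu^{k,X}$ and $\R\times E^X$. It is continuous in $X$, and $d_k(-1)\to0$.

Fix $t_1$ with $\max_{[-1,2]}\tau<t_1<t_2$. For $X\in[0,2]$ consider the flows $E'_{\alpha(X),s}$ with $s\in[0,t_2]$ and $E_{\alpha(X),s}$ with $s\in[t_1,t_2]$. They depend continuously on a compact set of parameters, and none of them equals the corresponding $E^X$. So there is a $\delta_1>0$ such that every limit $\R\times\nu$ as above within distance $\delta_1$ of $\R\times E^X$ satisfies
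\begin{equation}\label{open}
\nu=E_{\alpha(X),s}\quad\text{with }s<t_1 .
\end{equation}

\emph{The conservation law.} Suppose that $X_k\to X$, that $d_k\le\delta_1$ on $[-1,X_k]$, and that $\mu^{k,X_k}\to\R\times E_{\alpha(X),s}$. We claim that $s=\tau(X)$.

Fix a large $R$ and consider the long box
$$Q_k=\{-1\le\e_kx_1\le X_k,\quad|x_2|\le R,\quad|y_1|\le1,\quad0\le y_2\le2R\}.$$
Near the faces $x_2=\pm R$ the initial surface is a single almost flat sheet, at a distance of order $a_0R$ from the other one. By Lemma 2.3 this holds uniformly in $x_1$ for large $k$. We choose $R$ so large that 1.2(a) and (c) apply there at the scale $\sqrt{t_2}$. Then near each of the two faces the flow is a single graph over the $x$-plane for $0\le t\le t_1$. These graphs have bounded slope, are continuous up to $t=0$, and are smooth and Lagrangian for $t>0$. Denote by $y_1^\pm(x_1,t)$ and $\theta^\pm(x_1,t)$ the values of $y_1$ and $\theta$ at $x_2=\pm R$. By the definition of $L(U)$,
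$$y_1^\pm(x_1,0)=\pm\,\partial_1V_{\e_k}(x_1,R).$$

At the time $t_1$ the whole flow in $Q_k$ is a single smooth Lagrangian graph $y=y(x)$ if $k$ is large. Indeed, for any sequence $X_k'\in[-1,X_k]$ every limit of $\mu^{k,X_k'}$ satisfies \eqref{open}. Near $t_1$ such a limit is smooth with multiplicity one and has exactly one sheet in $y_2\ge0$. By 1.2(b) the convergence is smooth there.

Define
$$I_k(x_1)=\int_{-R}^Ry_2(x_1,x_2)\,dx_2-2V_{\e_k}(x_1,R)-\int_0^{t_1}(\theta^+-\theta^-)(x_1,t)\,dt .$$
We use the first equation of \eqref{graph} at the time $t_1$, and the second on the two faces. For any two values $\xi,\xi'$ of $x_1$ in the box this gives
\begin{align*}
\Bigl[\int_{-R}^Ry_2\,dx_2\Bigr]_\xi^{\xi'}&=\int_\xi^{\xi'}(y_1^+-y_1^-)(x_1,t_1)\,dx_1\\
&=\Bigl[2V_{\e_k}(x_1,R)+\int_0^{t_1}(\theta^+-\theta^-)\,dt\Bigr]_\xi^{\xi'} .
\end{align*}
So $I_k$ is constant. Note that this uses nothing about the interior of the box before the time $t_1$.

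We compute the limit of $I_k(X_k/\e_k)$, writing $\alpha=\alpha(X)$. The functions $\theta^\pm$ are bounded, and for each $t>0$ they converge to $\arctan(g^\alpha_{t-s})'(\pm R)$. Denote these limits again by $\theta^\pm$. Equation \eqref{csf} gives
$$\int_{-R}^R(g^\alpha_{t_1-s}-g^\alpha_{-s})\,dx_2=\int_{\max(s,0)}^{t_1}(\theta^+-\theta^-)\,dt .$$
If $X<0$, then $s=X=\tau(X)$, and by \eqref{pot} the limit is zero. If $X\ge0$, then $g^\alpha_{-s}=g^\alpha_{-X}$, and $\theta^+-\theta^-=2\alpha$ for $t<s$. So in both cases
$$I_k(X_k/\e_k)\longrightarrow2\alpha\,(\tau(X)-s).$$
The same computation at the left end gives $I_k(-1/\e_k)\to0$. Since $I_k$ is constant, $s=\tau(X)$.

\emph{Conclusion.} Suppose that $\max d_k$ does not tend to zero. After decreasing $\delta_1$ and passing to a subsequence, there is a first $X_k$ with $d_k(X_k)=\delta_1$. We may assume that $X_k\to X$ and that $\mu^{k,X_k}$ converges. By the claim the limit is $\R\times E_{\alpha(X),s}$ with $s=\tau(X)$, and $s\ge0$ if $X\ge0$. So the limit is $\R\times E^X$, which contradicts $d_k(X_k)=\delta_1$. Hence $\max d_k\to0$. Now the claim applies to every constant sequence $X_k=X\in[0,2]$ and gives $\max(\tau(X),0)=\tau(X)$.
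\end{proof}

The classical flow behaves differently. Its two sheets pass through each other until the tip of the translator arrives. By the smooth flow of $P_\e$ we mean the solution with bounded curvature, which is unique \cite{CY}.

\begin{proposition}
Let $0<\eta<1$. For small $\e$ the smooth flow of $P_\e$ exists on $[0,1-\eta]$. On this interval its translate by $-2\e^{-1}e_1$ converges to the static flow $\R\times C_{\alpha(2)}$ as $\e\to0$.
\end{proposition}

\begin{proof}
Put $\Lambda=\e^{-2}$ and let $M_t$ be the flow of $\Lambda N_\e$. We have to bound its curvature for $t\le(1-\eta)\Lambda$. By 2.2(d) and the short time estimate there are $K\ge1$ and $t_0>0$, independent of $\e$, with $|A|\le K-1$ for $t\le t_0$. We may assume $K^2\ge1/t_0$. It suffices to prove the following for large $\Lambda$: if $|A|\le3K$ on $[0,t^*]$ with $t^*\le(1-\eta)\Lambda$, then $|A|\le2K$ there.

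Under this assumption all $\nabla^jA$ are bounded independently of $\Lambda$. Define $v$ by $dx_1\wedge dx_2|_{M_t}=v\,d\mu$, and put
\begin{align*}
D&=\{-1\le x_1\le1-\tfrac\eta2,\ \ |x_2|\le\tfrac12,\ \ |y|\le\tfrac12\},\\
D'&=\{-3\le x_1\le1-\tfrac\eta4,\ \ |x_2|\le\tfrac34,\ \ |y|\le\tfrac34\}.
\end{align*}
Since $\alpha_0$ is small, 2.2(b) and (c) give $v\ge0.99$ on $M_0\cap\Lambda(B\setminus D)$.

\emph{Outside the interior of $\Lambda B$.} Here $N_\e$ is a fixed embedded surface which is flat at infinity. So 1.2(a) and (c) apply at the scale $\sqrt\Lambda$. They give $|A|^2\le1/t$, hence $|A|\le K$. They also give $v\ge0.95$ on $\partial(\Lambda B)$.

\emph{Inside $\Lambda D$.} The function $f=\theta+y_1$ solves the heat equation and has linear growth. By 2.1(a) it vanishes at all points of $M_0$ within distance $\eta\Lambda/4$ of $\Lambda D'$. Since $t\le\Lambda$, the weighted monotonicity formula \cite{EH} gives $|f|\le Ce^{-c_1\Lambda}$ in $\Lambda D'$, for some $c_1>0$. All derivatives of $f$ are bounded. By interpolation,
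$$|\nabla f|+|\nabla^2f|+|\nabla^3f|\le Ce^{-c_1\Lambda/2}$$
at the points of $\Lambda D'$ whose distance from its boundary is at least one.

The surfaces $M_t-te_1$ move with the normal velocity $H-e_1^\perp=J\nabla f$. Along the normal trajectories of this motion, the position, the tangent plane and $|A|$ change at rates bounded by $C(|\nabla f|+|\nabla^2f|+|\nabla^3f|)$. Follow the trajectory of a point $p\in M_t\cap\Lambda D$ backwards in time. At the time $t'$ the corresponding point of $M_{t'}$ is $p-(t-t')e_1+o(1)$, so it stays well inside $\Lambda D'$. It ends at a point $p_0=p-te_1+o(1)$ of $\cT$, and the total change of $v$ and $|A|$ is $o(1)$. Hence $|A|\le K$ at $p$. If $p\in\partial(\Lambda D)$, then $|p_0|\ge\eta\Lambda/2-1$, so $v\ge0.95$ at $p$ by 2.1(c).

\emph{Between the two.} We use Wang's formula for parallel forms and the usual inequality for the curvature \cite{Wa}:
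$$(\partial_t-\Delta)v\ge(v-|v'|)\,|A|^2,\qquad(\partial_t-\Delta)|A|^2\le-2|\nabla A|^2+10|A|^4 .$$
Here $dy_1\wedge dy_2|_{M_t}=v'd\mu$. The forms $dx_1\wedge dx_2\pm dy_1\wedge dy_2$ have comass one, so $|v'|\le1-v$. On the parabolic boundary of the region $\Lambda(B\setminus D)$ we have $v\ge0.95$ and $|A|\le K$. By the maximum principle $v\ge0.95$ throughout the region. Then
$$(\partial_t-\Delta)(v-0.9)\ge5|A|^2(v-0.9),\qquad(\partial_t-\Delta)|A|\le5|A|^3$$
where $A\ne0$. As in \cite{EH}, the quotient $|A|/(v-0.9)$ satisfies the maximum principle. It is therefore at most $20K$, and $|A|\le2K$. This proves the existence statement.

Over the disc of radius $\Lambda/2$ about $(2\Lambda,0)$ the flow in $\Lambda B$ has $v\ge0.95$ and does not meet $|y|=\Lambda$. So it consists of two graphs at all times, and each of them is a mean curvature flow by itself. We return to the scale of $P_\e$. After translation, each of the two initial graphs converges locally in $C^1$ to one of the planes $\R\times e^{\pm i\alpha(2)}\R$, by 2.1(c) and \eqref{U}. Now apply 1.2(c) to each graph.
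\end{proof}

\begin{corollary}
{\rm(a)} Let $0<\eta<\frac14$. There is an embedded Lagrangian plane $P\subset\C^2$, flat at infinity and with $|\theta|<\frac\pi4$, whose smooth flow exists on $[0,1-\eta]$, such that no Lagrangian weak flow on $[0,1+2\eta)$ agrees with the smooth flow on $[0,2\eta]$.

{\rm(b)} If $w=1$ and $h(2)>2$, then for small $\e$ no Lagrangian weak flow on $[0,3)$ starts from $P_\e$.
\end{corollary}

\begin{proof}
(a): Take $h=0$, and choose $w$ with $X/w(X)<1+\eta$ on $[0,2]$ and $2/w(2)<\eta$. As $\alpha_0\to0$, the function $\tau$ converges to $X/w(X)$. So for small $\alpha_0$ we have $\tau\le1+\eta$ on $[-1,2]$ and $\tau(2)\le\eta$. Suppose such weak flows existed for $P=P_{\e_k}$ with $\e_k\to0$. By Proposition 3.1 their limit at $X=2$ would be open after the time $\eta$. By Proposition 3.2 it would equal $\R\times C_{\alpha(2)}$ up to the time $2\eta$. This is a contradiction.

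(b): Here $\tau\le2$ on $[-1,2]$ and $\tau(2)<0$. Apply Proposition 3.1.
\end{proof}

\section{The compact case}

Let $\Sigma$ be an embedded Lagrangian in a K\"ahler manifold $M$ of complex dimension $n$. Let $P\subset\C^m$, $2\le m\le n$, be a properly immersed Lagrangian which is flat at infinity, with asymptotic plane $P_\infty$. Choose a small embedded sphere $\Gamma\subset\Sigma$ of dimension $n-m$ with an orthonormal framing of its normal bundle in $\Sigma$. If $m=n$, let $\Gamma$ be a point.

Take a Weinstein neighbourhood of $\Sigma$ whose fibres are orthogonal to $\Sigma$. It identifies a neighbourhood of $\Gamma$ in $M$ symplectically with a neighbourhood of $\Gamma\times\{0\}$ in $T^*\Gamma\times\C^m$. We can arrange that $\Sigma$ corresponds to $\Gamma\times P_\infty$, and that along $\Gamma\times\{0\}$ the metric and the complex structure are the standard product ones. For small $\rho>0$ let $\Sigma_\rho$ be obtained from $\Sigma$ by replacing $\Gamma\times P_\infty$ with $\Gamma\times\rho P$.

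\begin{lemma}
{\rm(a)} The volume changes by $O(\rho^m)$. If $M$ is Calabi--Yau and $\Sigma$ and $P$ are graded, then the angle of the new part is $\theta_\Sigma|_\Gamma+\theta_P+O(\rho)$.

{\rm(b)} Let $\Sigma$ be closed. After dilation by $1/\rho$ all $\nabla^jA$ of $\Sigma_\rho$ are bounded. As $\rho\to0$ every pointed limit is a plane or is congruent to $\R^{n-m}\times P$. At points of $\Gamma$ it is the latter.

{\rm(c)} If $m=2$ and $P$ is an embedded plane, then $\Sigma_\rho$ is the image of $\Sigma$ under a Hamiltonian isotopy supported near $\Gamma$.
\end{lemma}

\begin{proof}
The new part lies within distance $O(\rho)$ of $\Gamma$, which gives (a) and (b). By \cite[Theorem 1.1.A]{EP}, an embedded Lagrangian plane in $\C^2$ which is flat at infinity is the image of $P_\infty$ under a compactly supported Hamiltonian isotopy. Rescale its Hamiltonian, and multiply it by a cutoff function on $T^*\Gamma$ which equals one near the zero section. This gives (c).
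\end{proof}

Neighbourhoods of submanifolds refer to the $C^\infty$ topology.

\begin{theorem}
Let $M$ be a K\"ahler--Einstein manifold of complex dimension $n\ge2$, let $\Sigma\subset M$ be a closed embedded Lagrangian, and let $0<\delta<1$. There is a Hamiltonian isotopy, supported in any prescribed ball about a point of $\Sigma$, which takes $\Sigma$ to a Lagrangian $L$ with the following properties.

{\rm(a)} $\Vol(L)<\Vol(\Sigma)+\delta$. If $M$ is Calabi--Yau and $\Sigma$ is graded, then
$$\min\theta_\Sigma-\tfrac\pi4<\theta_L<\max\theta_\Sigma+\tfrac\pi4 .$$

{\rm(b)} For every Lagrangian in a neighbourhood of $L$ the maximal existence time $T$ of the smooth flow is finite, and no Lagrangian weak flow on $[0,(1+\delta)T)$ agrees with the smooth flow on $[0,\delta T]$.
\end{theorem}

\begin{proof}
Put $\eta=\delta/5$, take $P$ from Corollary 3.3(a), and let $L=\Sigma_\rho$. For small $\rho$, Lemma 4.1 gives the isotopy and (a). We claim that for small $\rho$ every Lagrangian sufficiently close to $\Sigma_\rho$ satisfies:

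(i) $T>(1-\eta)\rho^2$;

(ii) no Lagrangian weak flow on $[0,(1+2\eta)\rho^2)$ agrees with the smooth flow on $[0,2\eta\rho^2]$.

Otherwise there are $\rho_k\to0$ and counterexamples $L_k$ so close to $\Sigma_{\rho_k}$ that 4.1(b) holds for them too. Dilate by $1/\rho_k$. Let $K$ bound the curvature of the flow of $P$ on $[0,1-\eta]$. Suppose that, along a subsequence, the curvature of the flow of $L_k$ reaches $K+1$ for the first time at some $t_k\le1-\eta$. Take a pointed limit at the points where this happens. It is a smooth flow with bounded curvature which starts from a plane or from $\R^{n-2}\times P$, and it has a point with $|A|=K+1$. This contradicts uniqueness \cite{CY}. So (i) holds for large $k$. Moreover, near a point of $\Gamma$ the smooth flows converge on $[0,1-\eta]$ to the flow of $\R^{n-2}\times P$.

Hence (ii) fails for large $k$. By 1.2(b) a subsequence of the dilated weak flows converges to a Lagrangian weak flow in $\C^n$ on $[0,1+2\eta)$. On $[0,2\eta]$ it agrees with the smooth flow of $\R^{n-2}\times P$. Applying Lemma 1.4 $n-2$ times, we contradict Corollary 3.3(a). This proves the claim.

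The smooth flow is itself a Lagrangian weak flow \cite{Sm,Sm2}, so (ii) implies $T<\infty$. By (i) we have $\delta T\ge2\eta\rho^2$ and $(1+\delta)T\ge(1+2\eta)\rho^2$. Thus (ii) gives (b).
\end{proof}

Thomas and Yau \cite[Conjecture 7.3]{TY} conjectured long time existence and convergence under either of two stability conditions. We use their volume condition, as formulated in \cite[\S1]{Ne}. An almost calibrated $L$ is \emph{flow-stable} if
$$\Vol(L)\le\Bigl|\int_{L_1}\Omega\Bigr|+\Bigl|\int_{L_2}\Omega\Bigr|$$
whenever $L$ is Hamiltonian isotopic to a connected sum $L_1\#L_2$ of closed, connected, embedded, almost calibrated Lagrangians.

\begin{corollary}
Let $\Sigma$ be an embedded special Lagrangian sphere in a Ricci-flat K3 surface. Its Hamiltonian isotopy class contains a nonempty open set of flow-stable spheres whose smooth flow has no extension to a Lagrangian weak flow on $[0,\infty)$.
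\end{corollary}

\begin{proof}
Normalize $\theta_\Sigma=0$. By Theorem 4.2 it suffices to exclude, for small $\delta$, decompositions with $|Z_1|+|Z_2|<\Vol(\Sigma)+\delta$, where $Z_i=\int_{L_i}\Omega\ne0$. We have $[L_i]^2=-\chi(L_i)\ge-2$. The projection of $[L_i]$ to the maximal positive subspace spanned by $\omega$, $\re\Omega$ and $\im\Omega$ is bounded. So only finitely many classes occur. For small $\delta$ it follows that $|Z_1|+|Z_2|=\Vol(\Sigma)=Z_1+Z_2$, that is, $Z_1,Z_2>0$.

For the complex structure with K\"ahler form $\re\Omega$, the sphere $\Sigma$ is a smooth rational curve and the $[L_i]$ are $(1,1)$-classes of positive degree. By Riemann--Roch both are effective. This is impossible, because $\Sigma$ is the only effective divisor in its class.
\end{proof}

The surfaces in Corollary 3.3(b) have double points. In dimension three we can remove them while keeping the angle small.

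\begin{lemma}
Let $V$ be a function on a neighbourhood of $0\in\R^3$ with $|D^2V|\le a$, where $a$ is small. Assume that $0$ is a nondegenerate critical point with indefinite Hessian. Then the union of the graphs of $\pm\nabla V$ can be changed in an arbitrarily small ball, with an arbitrarily small change of volume, into an oriented Lagrangian which is embedded in that ball and has $|\theta|\le Ca$.
\end{lemma}

\begin{proof}
A cutoff at a small scale makes $V$ quadratic near $0$, with Hessian $S_0$. By shrinking the eigenvalues of one sign, join $S_0$ through nondegenerate matrices $S_\lambda$ to a matrix $S_1$ with $\operatorname{tr}\arctan S_1=0$. Closer to $0$, replace $V$ by $V(0)+\frac12\langle S_\lambda x,x\rangle$, where $\lambda$ is a function of $\log|x|$ that passes slowly from $0$ to $1$ as $|x|$ decreases. This creates no critical points, and the Hessian stays below $2a$.

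Near $0$ the two graphs are now transverse planes of angle zero. Their characteristic angles lie in $(0,\pi)$ and add up to $\pi$ or $2\pi$. Interchanging the planes interchanges the two cases. So they are the asymptotic planes of a Lawlor neck, an embedded special Lagrangian $S^2\times\R$ of angle zero \cite{La}, \cite[\S2.2]{Jo}. Its ends are gradient graphs of functions that decay like $r^{-1}$, with the corresponding decay of derivatives. Cut these functions off at a large radius, scale the neck down, and insert it.
\end{proof}

\begin{theorem}
Let $M$, $\Sigma$ and $\delta$ be as in Theorem 4.2, with $n\ge3$. There is a closed embedded Lagrangian $L$, equal to $\Sigma$ outside any prescribed ball about a point of $\Sigma$, which satisfies 4.2(a) and has the following property. No Lagrangian weak flow on $[0,\delta)$ starts from $L$, or from any Lagrangian in a neighbourhood of $L$. For $n=2$ the same holds with an immersed $L$.
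\end{theorem}

\begin{proof}
We first construct a model $P\subset\C^m$ with $m=\min(n,3)$. It will be flat at infinity, satisfy $|\theta|<\frac\pi4$, and admit no Lagrangian weak flow on some finite interval $[0,t_P)$. Take $w=1$, and choose $h$ such that $h(2)>2$ and $1$ is a regular value of $h'$. Fix a small $\e$. For $m=2$ we take $P=P_\e$ and use Corollary 3.3(b).

For $m=3$ let $U^0$ and $N^0$ be the function \eqref{U} and the embedded surface that belong to $h=0$. Insert $\rho N^0$ into $\R^3\subset\C^3$ along a unit circle $\Gamma$, as above. Let $x_3\in\R/2\pi\mathbb Z$ be the arc length on $\Gamma$. Over $\rho<x_1<3\rho$, $|x_2|<10\rho$, the part in $\rho B$ consists of two graphs. We replace them by the graphs of $\pm dV$, where
$$V(x,x_3)=\rho^2\bigl(U^0+\psi(x_3)(U-U^0)\bigr)(x/\rho),\qquad\psi=\tfrac12(1+\cos x_3).$$
Here $x=(x_1,x_2)$, and the functions are extended evenly in $x_2$.

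The self-intersections are the critical points of $V$. By the first sign condition they lie on $x_2=0$. There $\partial_1V=0$ means $\alpha_0\psi h'=\vartheta$. This forces $\psi>0$ and $h'>0$, and hence $h>0$. Then $\partial_3V=0$ forces $x_3=0$. As a function of $x_1/\rho\in[1,3]$, the angle $\vartheta$ is $C^1$-close to $\alpha_0$ for small $\e$, by the Gaussian decay of $\vartheta'$. So there are finitely many critical points, and at each of them the Hessian is diagonal with
$$\partial_1^2V\ne0,\qquad\partial_2^2V>0,\qquad\partial_3^2V<0 .$$
Moreover $|D^2V|\le Ca_0$. We remove these points by Lemma 4.4, applied in the present Darboux coordinates in balls of radius $o(\rho)$ and with a change of volume $o(\rho^3)$. The angle computed in these coordinates differs from the true one by $O(\rho)$. We obtain an embedded Lagrangian $P^\rho\subset\C^3$, flat at infinity, with $|\theta|<\frac\pi4$.

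After dilation by $1/\rho$ about the point $x_3=0$ of $\Gamma$, the $P^\rho$ converge regularly to $\R\times N_\e$. By 1.2(b), 1.3, 1.4 and Corollary 3.3(b), for small $\rho$ no Lagrangian weak flow on $[0,3\e^2\rho^2)$ starts from $P^\rho$. We fix such a $\rho$ and put $P=P^\rho$.

Now insert $P$ into $\Sigma$ at a new small scale $\rho'$, and let $L=\Sigma_{\rho'}$. Property 4.2(a) follows from Lemma 4.1. If the remaining assertion failed for a sequence $\rho'\to0$, then dilation, 1.2(b) and 1.3 would give a Lagrangian weak flow on $[0,t_P)$ starting from $\R^{n-m}\times P$. By Lemma 1.4 this is impossible.
\end{proof}

\subsection*{Remarks and questions}

If $M$ is compact, weak flows starting from the embedded submanifolds of Theorem 4.5 exist for all time. The theorem says that each of them, in particular Ilmanen's, fails to be Lagrangian on a set of times of positive measure. The constant $\pi/4$ comes only from the passage from the parabola to a plane in Proposition 2.2. If this step is omitted, paragraph 3 is unchanged and gives complete examples in $\C^2$ with arbitrarily small angle.

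Our results do not contradict the conjecture of Joyce \cite{Jo}, which assumes unobstructed Floer cohomology and allows necks to be opened at smooth double points. They show that some hypothesis on the initial data, and some surgery at smooth times, are both necessary. The time in Proposition 3.1 fits his picture. On the two smooth sheets the potentials at the crossing are approximately $\pm\alpha(X)(t-\tau(X))$, so $\tau(X)$ is the time at which their difference changes sign. We expect the examples of Theorem 4.5 to be obstructed, but have not proved this.

We have not identified the singularity in Theorem 4.2. It should form when the tip of the translator reaches the first local maximum of $\tau$. Is the Lagrangian condition lost immediately after the time $T$? Does a Lagrangian weak flow exist for all time if one opens a neck at the local minimum of $\tau$? Finally, in Theorem 4.5 the third dimension was needed to remove the double points. Does every closed, embedded, graded Lagrangian surface in a compact Calabi--Yau surface admit a Lagrangian weak flow for all time?

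\end{document}
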